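\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Holomorphic leaves for almost $C^{1,1}$ solutions]{Holomorphic leaves for almost $C^{1,1}$ solutions of the homogeneous complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Monge-Amp\`ere foliation is constructed for plurisubharmonic solutions of $(dd^cu)^m=0$ in $\C^m$ whose Laplacian is merely bounded. Through every nondegenerate point there passes a unique holomorphic disc, of definite size, along which $u$ is harmonic, and the current $(dd^cu)^{m-1}$ is laminar. The same holds in higher corank. By examples of Dujardin, the bound on the Laplacian cannot be replaced by $C^{1,\alpha}$ regularity. As applications, entire solutions with bounded Laplacian are shown to be cylinders, and every geodesic joining two K\"ahler metrics is shown to be generated by an almost everywhere defined symplectic flow with real analytic trajectories.
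\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the geometry of solutions of the degenerate complex Monge-Amp\`ere equation $\det(u_{i\bar j})=f\geq 0$ in $m$ variables. Once $f$ is allowed to vanish, the regularity theory ends at the second derivatives. Bounds on $\Delta u$ were obtained under conditions on $f^{1/(m-1)}$ by B\l ocki \cite{blocki}, Picard \cite{picard}, and Dinew, Pli\'s and Zhang \cite{dpz}. As in \cite{blocki,picard}, a function with locally bounded Laplacian will be called almost $C^{1,1}$. Geodesics in the space of K\"ahler metrics have this regularity by the work of Chen \cite{chen}. They are in fact $C^{1,1}$ \cite{ctw}, but need not be $C^2$ \cite{lv,dl}.

On an open set where $f$ vanishes, the equation becomes
\begin{equation}\label{hcma}
(dd^cu)^m=0.
\end{equation}
If $u$ is of class $C^3$ and $(u_{i\bar j})$ has constant rank, Bedford and Kalka \cite{bk} showed that the kernel of $(u_{i\bar j})$ integrates to a foliation by complex submanifolds on which $u$ is pluriharmonic. This foliation underlies the work of Lempert \cite{lempert} on convex domains and of Semmes \cite{semmes} and Donaldson \cite{donaldson} on geodesics. Its construction rests on the Frobenius theorem, and so needs one more derivative than the estimates provide. For an almost $C^{1,1}$ solution the kernel is only a measurable distribution.

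Without some regularity there are no leaves. Dujardin \cite{dujardin} constructed solutions of \eqref{hcma} in dimension two, of class $C^{1,\alpha}$ for every $\alpha<1$, such that $dd^cu$ is nonzero and its support contains no holomorphic disc. He notes that laminarity is expected for potentials of class $C^2$. For the boundary value problem on the product of a disc and a K\"ahler manifold, discs attached to the boundary were studied by Donaldson \cite{donaldson} and by Chen and Tian \cite{ct}, but Ross and Witt Nystr\"om \cite{rwn} showed that such discs need not be dense. As far as we know, the existence of local leaves for almost $C^{1,1}$ solutions, or for $C^{1,1}$ solutions, has remained open.

We shall show that a bound on the Laplacian is enough, in every dimension and for every rank. The following definition will be used.

\begin{defi}\label{def}
Let $\Omega\subset\C^m$ be open and $1\leq r\leq m-1$. We write $\cP_r(\Omega)$ for the set of almost $C^{1,1}$ plurisubharmonic functions $u$ on $\Omega$ with $(dd^cu)^{r+1}=0$. Let $\Pi$ be an affine complex $r$-plane and $0<\lambda,\epsilon\leq1$. A point $x_0\in\Pi\cap\Omega$ is $(\lambda,\epsilon)$-nondegenerate along $\Pi$ if there is a function $v$ on $\Pi\cap B(x_0,\epsilon)$ such that
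$$v\leq u,\qquad v(x_0)=u(x_0),\qquad v-\lambda|x|^2\ \text{ is plurisubharmonic}.$$
It is nondegenerate if this holds for some $\Pi$, $\lambda$ and $\epsilon$.
\end{defi}

Equation \eqref{hcma} is the case $r=m-1$. Almost every point at which $(u_{i\bar j})$ has rank $r$ is nondegenerate. We call a holomorphic disc $\gamma$ \emph{harmonic} if $u\circ\gamma$ is harmonic. The main result is as follows.

\begin{thm}\label{main}
Let $u\in\cP_r(\Omega)$ and let $x_0$ be a nondegenerate point. There is a complex submanifold $\Gamma\ni x_0$ of dimension $m-r$ on which $u$ is pluriharmonic. Every harmonic disc centered at $x_0$ lies in $\Gamma$ near its center.

Suppose moreover that $B(x_0,2)\subset\Omega$, that $dd^cu\leq dd^c|x|^2$ on this ball, and that $x_0$ is $(\lambda,\epsilon)$-nondegenerate along $\Pi$. Then $\Gamma$ can be taken to be a graph over a ball of radius $c\lambda^p$ in $\Pi^\perp$, with slope at most $(c\lambda^p)^{-1}$. The constants $c,p>0$ depend only on $m$.
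\end{thm}

These leaves fit together in a Lipschitz manner. In coordinates $(z,w)\in\C^{m-r}\times\C^r$, let $D$ be a closed ball with center $z_0$ and let $A\subset\C^r$ be compact. Suppose that $\Phi(z,a)=(z,g_a(z))$ is a bi-Lipschitz map from a neighbourhood of $D\times A$ into $\Omega$, holomorphic in $z$, with $g_a(z_0)=a$. Suppose also that $u(z,g_a(z))$ is pluriharmonic in $z$ for each $a\in A$. We then call $\cK=\Phi(D\times A)$ a \emph{flow box}, and the graphs $\Gamma_a=\Phi(D\times\{a\})$, $a\in A$, its plaques.

\begin{thm}\label{laminar}
Let $u\in\cP_r(\Omega)$. Countably many flow boxes cover almost all points at which $(u_{i\bar j})$ has rank $r$, and in each of them
\begin{equation}\label{boxformula}
\mathbf 1_{\cK}\,(dd^cu)^r=\int_A[\Gamma_a]\,d\nu(a),\qquad \nu=\big(dd^cu(z_0,\cdot)\big)^r .
\end{equation}
Hence $(dd^cu)^r$ is laminar in the sense of \cite{bls}: it is an integral of currents of integration over pairwise disjoint complex submanifolds.

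If the restriction of $dd^cu$ to one $r$-plane through $x_0$ dominates a K\"ahler form near $x_0$, then some flow box is a neighbourhood of $x_0$.
\end{thm}

In particular, a $C^2$ solution of constant rank has a Lipschitz Monge-Amp\`ere foliation, and for every almost $C^{1,1}$ solution of \eqref{hcma} in $\C^2$ the current $dd^cu$ is laminar. Dujardin's examples show that the regularity assumption is sharp in the H\"older scale. Nondegeneracy cannot be dropped from Theorem \ref{main}: an example of Sibony, recalled in \cite{dujardin}, gives a $C^{1,1}$ solution and a point lying on no harmonic disc. The function $|x_1x_2|^2$ shows that the size of the graph must shrink with $\lambda$. We make no attempt to find the best exponent $p$.

We do not integrate the kernel of $dd^cu$. The leaves are obtained as limits of complete intersections cut out by holomorphic functions bounded by $e^{ku/2}$, as $k\to\infty$. Each covariant derivative of such a function costs a factor $\sqrt k$. The main new estimate, Proposition \ref{bernstein}, says that in a wedge product of $r+1$ of these derivatives, one of them costs nothing. The idea of studying almost $C^{1,1}$ solutions through the weights $e^{-ku}$ is due to Berman and Berndtsson \cite{bb}.

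We give two applications. The first is a complex analogue of the cylinder theorem of Hartman and Nirenberg \cite{hn}.

\begin{thm}\label{liouville}
Let $u$ be a plurisubharmonic solution of \eqref{hcma} on $\C^m$ with $\Delta u\in L^\infty(\C^m)$. After a linear change of coordinates, $u$ is the sum of a pluriharmonic function and a function of $m-1$ variables.
\end{thm}

The second needs some notation. Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and let $(\phi_t)_{0\leq t\leq1}$ be the geodesic joining two smooth K\"ahler potentials. We regard it as a function $\phi$ on $\{0<\re\tau<1\}\times M$ which depends on $\tau$ only through $t=\re\tau$. By \cite{chen}, the current $\Theta=\omega+dd^c\phi$ is positive, has bounded coefficients, and satisfies $\Theta^{n+1}=0$. We put $\omega_t=\omega+dd^c\phi_t$. When the geodesic is smooth and the $\omega_t$ are K\"ahler, the leaves of $\Theta$ define a flow which identifies the forms $\omega_t$ with one another \cite{semmes,donaldson}. This picture survives in general.

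\begin{thm}\label{geodesic}
Fix $t_0\in(0,1)$.

{\rm (a)} For $\omega_{t_0}^n$-almost every $x\in M$ there is a holomorphic map $\gamma_x$ from a neighbourhood of the segment $(0,1)\subset\C$ to $M$, with $\gamma_x(t_0)=x$, along whose graph the local potentials of $\Theta$ are harmonic. Its germ along the segment is unique. For each $t\in(0,1)$, the map $F_t(x)=\gamma_x(t)$ sends the measure $\omega_{t_0}^n$ to $\omega_t^n$. Its approximate differential exists and satisfies $F_t^*\omega_t=\omega_{t_0}$ at $\omega_{t_0}^n$-almost every point.

{\rm (b)} If $\omega_{t_0}\geq c\,\omega$ for some $c>0$, then for $t$ near $t_0$ the map $F_t$ is a bi-Lipschitz homeomorphism of $M$, and $\omega_t\geq c'\omega$ for some $c'>0$.
\end{thm}

\section{Preliminaries}

We set $dd^c=i\partial\bar\partial$. Subscripts on $u$ denote partial derivatives, and for a vector $\tau$ we write $h_\tau=\sum\tau_i\partial_ih$. The ball of radius $R$ about the origin is $B_R$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $m$.

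Let $u\in\cP_r(\Omega)$. Then $u\in W^{2,q}_{loc}$ for all finite $q$. Thus $u$ is $C^1$ and has a second order Taylor expansion almost everywhere, and the equation says that $(u_{i\bar j})$ has rank at most $r$ almost everywhere. After multiplying $u$ by a constant, we may assume locally that
\begin{equation}\label{normal}
0\leq dd^cu\leq dd^c|x|^2 .
\end{equation}
This means that $u$ and $|x|^2-u$ are plurisubharmonic, so it passes to every affine subspace. In particular, the restriction of $u$ to any $r$-plane $\Pi$ has a second order expansion at almost every point of $\Pi$. If the Levi form of the expansion at $x_0$ is larger than $\lambda$, then $x_0$ is $(\lambda,\epsilon)$-nondegenerate for some $\epsilon$. Indeed, we can take for $v$ the Taylor polynomial minus a small multiple of $|x-x_0|^2$.

The restriction of $u$ to any $(r+1)$-plane is \emph{maximal}. That is, if $v$ is continuous and plurisubharmonic on a closed ball of the plane contained in $\Omega$, then $v-u$ attains its maximum on the boundary. For almost every plane of a parallel family, this follows from Fubini's theorem and the comparison principle \cite{bt}. The remaining planes follow by continuity.

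We shall use H\"ormander's $L^2$ estimate and the following form of the Ohsawa-Takegoshi theorem \cite{ot,ohsawa}. Let $U\subset\C^l$ be pseudoconvex, $\Pi$ a linear subspace, possibly $\{0\}$, and $\chi$ a plurisubharmonic function on $U$. Every holomorphic function $f$ on $\Pi\cap U$ has a holomorphic extension $F$ with
\begin{equation}\label{OT}
\int_U|F|^2e^{-\chi}(1+|x|^2)^{-l-1}\leq C_l\int_{\Pi\cap U}|f|^2e^{-\chi}.
\end{equation}

Let $k\geq100$ be a real number. For a holomorphic function $s$, we put
$$Ds=\partial s-ks\,\partial u,\qquad \|s\|^2=|s|^2e^{-ku},\qquad \|Ds\|^2=|Ds|^2e^{-ku}.$$
These are pointwise norms. A product of $j$ such factors is measured with the weight $e^{-jku}$. The next lemma is standard; compare \cite{lindholm}.

\begin{lem}\label{mean}
If $u$ satisfies \eqref{normal} and $s$ is holomorphic on the ball $B(x,k^{-1/2})\subset\C^m$, then
$$\|s(x)\|^2+k^{-1}\|Ds(x)\|^2\leq Ck^m\int_{B(x,k^{-1/2})}\|s\|^2 .$$
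\end{lem}

\begin{proof}
By scaling, it suffices to prove the same inequality for $k=1$ and $x=0$. The Poincar\'e lemma and H\"ormander's estimate give a real function $v$ on $B_1$ with $dd^cv=dd^cu$ and $\int v^2\leq C$. Since $\Delta v$ is bounded, $|v|+|\nabla v|\leq C$ on $B_{1/2}$. Write $u-v=\log|\sigma|^2$ with $\sigma$ holomorphic and nowhere zero. Then $Ds=\sigma\big(\partial(s/\sigma)-(s/\sigma)\partial v\big)$, and the Cauchy estimates for $s/\sigma$ give the result.
\end{proof}

Fix two smooth nonnegative radial mollifiers $\eta$ and $\tilde\eta$ with $\eta+|\nabla\eta|\leq C\tilde\eta$. Let $u_\delta$ and $\tilde u_\delta$ be the corresponding regularizations at scale $\delta$. Under \eqref{normal}, we have $u_\delta\to u$ in $C^1_{loc}$, $u_\delta\geq u$, and
\begin{equation}\label{close}
0\leq\tilde u_\delta-u\leq C\delta^2 .
\end{equation}
For a unit vector $\tau$, put $q=(\tilde u_\delta)_{\tau\bar\tau}$. Since $u_{\tau\bar\tau}\geq0$, and by the Cauchy-Schwarz inequality for $dd^cu_\delta$,
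\begin{equation}\label{moll}
|(u_\delta)_{j\bar\tau}|^2\leq(u_\delta)_{\tau\bar\tau}\leq Cq,\qquad |\nabla(u_\delta)_{\tau\bar\tau}|\leq Cq/\delta .
\end{equation}

\begin{lem}\label{discs}
If $\gamma$ is a harmonic disc, then each $u_j\circ\gamma$ is holomorphic. At a point where $u$ has a second order expansion, $\gamma'$ lies in the kernel of $(u_{i\bar j})$.
\end{lem}

\begin{proof}
By \eqref{moll}, $|\partial_{\bar\zeta}((u_\delta)_j\circ\gamma)|^2\leq(u_\delta\circ\gamma)_{\zeta\bar\zeta}$. The right side is nonnegative and tends weakly to zero, so it tends to zero in $L^1_{loc}$. This proves the first claim. For the second, $(u_{i\bar j})$ is semipositive and its quadratic form vanishes on $\gamma'$.
\end{proof}

\section{First Order Estimates}

Theorem \ref{main} will be deduced from the two estimates below. Lemma \ref{mean} alone would give $k^m$ in the first and $k^{r+1}$ in the second.

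\begin{prop}\label{bernstein}
Let $u\in\cP_r(B_2)$ satisfy \eqref{normal}, and let $k\geq100$.

{\rm (a)} If $s$ is holomorphic on $B_2$, then $\displaystyle\sup_{B_1}\|s\|^2\leq Ck^r\int_{B_2}\|s\|^2$.

{\rm (b)} If $s_0,\dots,s_r$ are holomorphic and $\|s_j\|\leq1$ on $B_1$, then
$$\|Ds_0\wedge\dots\wedge Ds_r\|^2\leq Ck^r\qquad\text{on }B_{1/2}.$$
\end{prop}

\begin{proof}
Fix the point $x_0$ at which the estimate is to be proved, and an $(r+1)$-plane $\Pi$ through it. We work in $\Pi$, where $u$ is maximal, and mollify within $\Pi$. We denote by $\cE$ any quantity satisfying
$$|\cE|\leq N(\delta+q/\delta),\qquad q=(\tilde u_\delta)_{\tau\bar\tau}.$$
Here $N$ may depend on $u$, $k$ and the holomorphic functions involved, but not on $\delta$, the point, or the unit vector $\tau$. Note that $\sqrt q\leq\delta+q/\delta$.

We first record a maximum principle. Let $H_\delta$ be smooth functions on a closed ball of $\Pi$, converging uniformly to $H$, and suppose that
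\begin{equation}\label{almostpsh}
(H_\delta)_{\tau\bar\tau}\geq-\cE\qquad\text{for all unit vectors }\tau .
\end{equation}
Then $H$ attains its maximum on the boundary. Indeed, the function $H_\delta+N\delta|x|^2+N\tilde u_\delta/\delta$ is plurisubharmonic. By maximality of $u$,
$$H_\delta+N\delta|x|^2+N(\tilde u_\delta-u)/\delta$$
attains its maximum on the boundary, and by \eqref{close} it converges uniformly to $H$.

Next, consider a function of the form $F=F^0+\sum_jF^j(u_\delta)_j$ with $F^0,F^j$ holomorphic. For $l>0$, set
$$W=|F|^2e^{-lu_\delta},\qquad D^\delta_\tau F=F_\tau-l(u_\delta)_\tau F .$$
Direct differentiation gives
\begin{align*}
e^{lu_\delta}W_\tau&=D^\delta_\tau F\,\bar F+F\,\overline{F_{\bar\tau}},\\
e^{lu_\delta}W_{\tau\bar\tau}&=|D^\delta_\tau F|^2+|F_{\bar\tau}|^2+2\re\big[(F_{\tau\bar\tau}-l(u_\delta)_\tau F_{\bar\tau})\bar F\big]-l(u_\delta)_{\tau\bar\tau}|F|^2 .
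\end{align*}
The quantities $F$ and $\nabla u_\delta$ are bounded independently of $\delta$. By \eqref{moll}, both
$$F_{\bar\tau}=\sum_jF^j(u_\delta)_{j\bar\tau}\quad\text{and}\quad F_{\tau\bar\tau}=\sum_j\big(F^j_\tau(u_\delta)_{j\bar\tau}+F^j(u_\delta)_{\tau\bar\tau j}\big)$$
are of type $\cE$, and so is $(u_\delta)_{\tau\bar\tau}$. Therefore
\begin{equation}\label{bochner}
W_{\tau\bar\tau}\geq|D^\delta_\tau F|^2e^{-lu_\delta}-\cE,\qquad |W_\tau|\leq W^{1/2}|D^\delta_\tau F|e^{-lu_\delta/2}+\cE .
\end{equation}
If $\chi$ is a cutoff function, then by the Cauchy-Schwarz inequality
\begin{equation}\label{cutoff}
(\chi^2W)_{\tau\bar\tau}\geq-\big(4|\chi_\tau|^2+|(\chi^2)_{\tau\bar\tau}|\big)W-\cE .
\end{equation}

We now prove (b). Let $\chi$ be supported in $B(x_0,1/4)$ with $\chi(x_0)=1$. Put
$$Q=\det\big(\partial_is_j-ks_j(u_\delta)_i\big),\qquad W=|Q|^2e^{-(r+1)ku_\delta},$$
where $i$ runs over orthonormal coordinates of $\Pi$. The matrix is a rank one perturbation of $(\partial_is_j)$. Hence $Q$ is affine in $\partial u_\delta$, and \eqref{cutoff} applies to $W$. By Lemma \ref{mean} and the convergence of $u_\delta$ in $C^1$, we have $|D^\delta s_j|^2e^{-ku_\delta}\leq Ck$ on $B(x_0,1/4)$ for small $\delta$. Given $\tau$, complete it to an orthonormal frame and expand $Q$ along the corresponding row. This gives
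$$W\leq Ck^r\sum_j|D^\delta_\tau s_j|^2e^{-ku_\delta}.$$
By \eqref{bochner} and \eqref{cutoff}, the test function
$$H_\delta=\chi^2W+C_1k^r\sum_j|s_j|^2e^{-ku_\delta}$$
satisfies \eqref{almostpsh} if $C_1=C_1(m)$ is large. On the boundary of $B(x_0,1/4)$ it is at most $C_1(r+1)k^r$. The maximum principle thus bounds the restriction to $\Pi$ of $Ds_0\wedge\dots\wedge Ds_r$ at $x_0$. Letting $\Pi$ run over the coordinate planes through $x_0$, we obtain (b).

For (a), let $\chi$ equal $1$ on $B(x_0,1/5)$ and be supported in $B(x_0,4/5)$. Put $Y=\{y\in\Pi:\frac1{10}<|y-x_0|<\frac9{10}\}$ and
$$I=\int_Y\|s\|^2,\qquad P(x)=\int_Y\log\big(k^{-1}+|x-y|^2\big)\,\|s(y)\|^2\,dV(y).$$
The function $P$ is smooth and plurisubharmonic. It satisfies $P\leq CI$ on $B(x_0,4/5)$, and $P(x_0)\geq-CI$. The Levi form of $\log(k^{-1}+|x|^2)$ is at least $k/4$ where $|x|\leq k^{-1/2}$. Therefore, if $\frac15\leq|x-x_0|\leq\frac45$, Lemma \ref{mean} in dimension $r+1$ gives
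$$P_{\tau\bar\tau}(x)\geq\frac k4\int_{\Pi\cap B(x,k^{-1/2})}\|s\|^2\geq ck^{-r}\|s(x)\|^2 .$$
By \eqref{cutoff}, the function $H_\delta=\chi^2|s|^2e^{-ku_\delta}+C_1k^rP$ satisfies \eqref{almostpsh} on $B(x_0,4/5)$ for large $C_1$. Comparing its value at $x_0$ with its boundary values, we get $\|s(x_0)\|^2\leq Ck^rI$. Finally we average over all planes $\Pi$ through $x_0$. Since $Y$ stays away from $x_0$, the average of $I$ is at most $C\int_{B_2}\|s\|^2$.
\end{proof}

\section{Construction of the Leaves}

In this section we write $x=(z,w)\in\C^d\times\C^r$, where $d=m-r$. We assume that $u\in\cP_r(B_2)$ satisfies \eqref{normal}, and that the origin is $(\lambda,\epsilon)$-nondegenerate along $\Pi=\{z=0\}$. The letter $K$ denotes a constant of the form $C\lambda^{-p}$ with $C,p\geq1$ depending only on $m$. It may change from line to line, but it never depends on $\epsilon$ or $k$.

\begin{lem}\label{peak}
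There is $k_0=k_0(m,\lambda,\epsilon)$ such that for each $k\geq k_0$ there are holomorphic functions $s_0,\dots,s_r$ on $B_2$ with $\|s_j\|\leq K$ on $B_1$ and $\|s_0(0)\|=1$, for which $G=(s_1/s_0,\dots,s_r/s_0)$ satisfies
$$G(0)=0,\qquad \frac{\partial G}{\partial w}(0)=\sqrt k\,\mathrm{Id}.$$
\end{lem}

\begin{proof}
Let $v$ be as in Definition \ref{def}. Apply \eqref{OT} on $\Pi\cap B_\epsilon$, in the variable $\sqrt{k\lambda}\,w$, to the subspace $\{0\}$ and the weight $k(v-\lambda|w|^2)$. Since $v\leq u$ with equality at $0$, we obtain a holomorphic function $f$ with $\|f(0)\|=1$ and
$$\int_{\Pi\cap B_\epsilon}\|f\|^2e^{k\lambda|w|^2/2}\leq C(k\lambda)^{-r}.$$
The functions $f_0=f$ and $f_j=\sqrt k\,w_jf$ then satisfy $\int\|f_j\|^2e^{k\lambda|w|^2/4}\leq Kk^{-r}$.

Let $\chi$ be a cutoff function supported in $B_\epsilon$ and equal to $1$ on $B_{\epsilon/2}$. Solve $\bar\partial e_j=f_j\bar\partial\chi$ on $\Pi\cap B_2$ by H\"ormander's theorem, with the weight $ku+|w|^2+(r+1)\log|w|^2$. This gives
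$$\int_{\Pi\cap B_2}\|e_j\|^2|w|^{-2r-2}\leq K\epsilon^{-2r-4}e^{-k\lambda\epsilon^2/16}k^{-r}.$$
In particular $e_j$ vanishes to second order at $0$. So $\chi f_j-e_j$ is holomorphic on $\Pi\cap B_2$ and has the same $1$-jet at $0$ as $f_j$. For $k\geq k_0$, its squared $L^2$ norm is at most $Kk^{-r}$. By \eqref{OT} it has an extension $s_j$ with $\int_{B_2}\|s_j\|^2\leq Kk^{-r}$. Proposition \ref{bernstein}(a) gives $\|s_j\|\leq K$ on $B_1$.
\end{proof}

After a translation, a rotation and a rescaling, Theorem \ref{main} follows from the next statement. Its uniqueness assertion is the case $\gamma(0)=0$ of \eqref{stability}. We write $\mathbb D$ for the unit disc.

\begin{prop}\label{leaf}
There is a holomorphic map $g:\{|z|<1/K\}\to\C^r$ with $g(0)=0$ and $|dg|\leq K$, such that $u$ is pluriharmonic on the graph of $g$. Moreover, there is $\epsilon_0=\epsilon_0(m,\lambda,\epsilon)>0$ such that every harmonic disc $\gamma=(\gamma^z,\gamma^w):\mathbb D\to B_1$ with $|\gamma(0)|\leq\epsilon_0$ satisfies
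\begin{equation}\label{stability}
|\gamma^w(\zeta)-g(\gamma^z(\zeta))|\leq K|\gamma(0)|\qquad\text{for }|\zeta|\leq1/K .
\end{equation}
\end{prop}

\begin{proof}
Fix $k\geq k_0$, and let $s_j$ and $G$ be given by Lemma \ref{peak}. Put
$$\psi=ku-\log|s_0|^2,\qquad U=\{x\in B_{1/2}:\psi(x)<2\}.$$
On $U$ we have $Ds_0=-s_0\,\partial\psi$ and $Ds_j=s_0\,dG_j+G_jDs_0$, so that
$$Ds_0\wedge\dots\wedge Ds_r=-s_0^{r+1}\,\partial\psi\wedge dG_1\wedge\dots\wedge dG_r .$$
Since $\|s_0\|\geq e^{-1}$ on $U$, Lemma \ref{mean} and Proposition \ref{bernstein}(b) give
\begin{equation}\label{bounds}
\begin{gathered}
|G|\leq K,\qquad |\partial\psi|+|dG|\leq K\sqrt k,\\
|\partial\psi\wedge dG_1\wedge\dots\wedge dG_r|\leq Kk^{r/2}.
\end{gathered}
\end{equation}

We first show that the branch of $\{G=0\}$ through the origin has a size independent of $k$. Define holomorphic vector fields $\xi_1,\dots,\xi_d$ on $U$ by
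$$(\xi_ah)\,dz\wedge dw=k^{-r/2}\,dz_1\wedge\dots\wedge\partial h\wedge\dots\wedge dz_d\wedge dG_1\wedge\dots\wedge dG_r .$$
Here $\partial h$ stands in the place of $dz_a$, and $dz\wedge dw$ is the standard holomorphic volume form. Put $J=k^{-r/2}\det(\partial G/\partial w)$. Then $\xi_aG=0$, $\xi_az_b=J\delta_{ab}$ and $J(0)=1$. By \eqref{bounds},
\begin{equation}\label{key}
|\xi_a|+|J|\leq K,\qquad |\xi_a\psi|\leq K\qquad\text{on }U.
\end{equation}
The second inequality is where Proposition \ref{bernstein}(b) is needed.

For $\tau\in\C^d$, solve $\dot x=\sum\tau_a\xi_a(x)$ with $x(0)=0$. Since $\psi(0)=0$, \eqref{key} shows that for $|\tau|\leq1/K$ the solution stays, up to time $1$, in the compact subset $\{|x|\leq\frac14,\ |\psi|\leq1\}$ of $U$. Its value $h(\tau)$ at time $1$ is holomorphic in $\tau$, and $G\circ h=0$. The differential of $z\circ h$ at $0$ is the identity. By the Cauchy estimates, on a smaller ball $|\tau|\leq1/K$ this differential stays within $1/2$ of the identity, and $|J\circ h|\geq1/2$. The image of $h$ therefore contains the graph of a holomorphic map $g_k$ over $\{|z|<R\}$, where $R=1/K$, with $g_k(0)=0$ and $|dg_k|\leq K$. This graph lies in $\overline B_{1/4}$, and on it
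\begin{equation}\label{ongraph}
G=0,\qquad|\psi|\leq1,\qquad|J|\geq\tfrac12 .
\end{equation}
Thus $u(z,g_k(z))$ differs by at most $1/k$ from the pluriharmonic function $k^{-1}\log|s_0(z,g_k(z))|^2$. Let $g$ be a limit of the $g_k$ along a sequence $k\to\infty$. Then $u(z,g(z))$ is pluriharmonic, which proves the first assertion.

To prove \eqref{stability}, we show that harmonic discs are trapped in a thin tube around the graph of $g_k$. Fix $|z|<R$. By \eqref{bounds} and \eqref{ongraph}, the point $(z,g_k(z)+k^{-1/2}y)$ lies in $U$ for $|y|\leq1/K$. The map
$$y\mapsto G\big(z,g_k(z)+k^{-1/2}y\big)$$
is holomorphic and bounded by $K$ on this ball. It vanishes at $y=0$, where its Jacobian determinant is $J$. By the Cauchy estimates there are $\kappa,\kappa'\leq1$, both of the form $1/K$, such that
\begin{equation}\label{wall}
|G(z,w)|\geq\kappa'\qquad\text{if }|z|<R\text{ and }|w-g_k(z)|=\kappa k^{-1/2}.
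\end{equation}

Now let $\gamma:\mathbb D\to B_1$ be a harmonic disc with $|\gamma(0)|\leq bk^{-1/2}$, where $b$ is small. If $b\leq1/K$, then \eqref{bounds} gives
$$\psi(\gamma(0))\leq1,\qquad|G(\gamma(0))|\leq Kb,\qquad|\gamma^w(0)-g_k(\gamma^z(0))|\leq Kbk^{-1/2}.$$
Write $ku\circ\gamma=\log|\sigma|^2$ with $\sigma$ holomorphic and nowhere zero on $\mathbb D$. The functions $\hat s_j=(s_j\circ\gamma)/\sigma$ are holomorphic and bounded by $K$, and $|\hat s_0(0)|\geq e^{-1/2}$. The components of $G\circ\gamma$ are $\hat s_j/\hat s_0$, so the Schwarz lemma gives
$$|G(\gamma(\zeta))|\leq K(b+|\zeta|)\qquad\text{for }|\zeta|\leq1/K.$$
Choose $b$ and $\zeta_0$, of the form $1/K$, so that $\gamma(0)$ lies inside the tube bounded by \eqref{wall}, and so that $|G\circ\gamma|<\kappa'$ and $|\gamma^z|<R$ on $\{|\zeta|\leq\zeta_0\}$. Then this part of the disc cannot reach the boundary of the tube. Hence
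\begin{equation}\label{trapped}
|\gamma^w(\zeta)-g_k(\gamma^z(\zeta))|\leq k^{-1/2}\qquad\text{for }|\zeta|\leq\zeta_0 .
\end{equation}

Applied to the harmonic discs $\zeta\mapsto(\zeta z,g(\zeta z))$ with $|z|<R$, this gives $|g-g_k|\leq k^{-1/2}$ on $\{|z|<\zeta_0R\}$, for every $k\geq k_0$. Finally, let $\gamma$ be any harmonic disc in $B_1$ with
$$|\gamma(0)|\leq\epsilon_0:=\min(bk_0^{-1/2},\ \zeta_0R/2).$$
Take $k=b^2/|\gamma(0)|^2$, or let $k\to\infty$ if $\gamma(0)=0$. Together with \eqref{trapped}, the bound on $g-g_k$ yields \eqref{stability}.
\end{proof}

\section{Laminarity}

We keep the coordinates $(z,w)$ and the convention for $K$. We first assemble the leaves into flow boxes.

\begin{prop}\label{boxes}
Let $u\in\cP_r(B_3)$ satisfy \eqref{normal}. Let $E\subset B_1$ be a set of points, each $(\lambda,\epsilon)$-nondegenerate along the plane $\{z=\mathrm{const}\}$ through it, and let $(z_0,w_0)\in E$. If the diameter of $E$ is less than a constant depending on $m$, $\lambda$ and $\epsilon$, then $E$ lies in a flow box for which $D$ has center $z_0$ and radius $1/K$.
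\end{prop}

\begin{proof}
For $x=(z_x,w_x)\in E$, let the graph of $g^x$ be the leaf through $x$ given by Proposition \ref{leaf}. Let $y\in E$ and put $h=g^y-g^x$. Then $|h(z_x)|\leq K|x-y|\leq\epsilon_0$ if $E$ is small. Apply \eqref{stability} at $x$ to the discs $\zeta\mapsto(z_x+\zeta e,g^y(z_x+\zeta e))$ with $|e|\leq1/K$. This gives $|h(z)|\leq K|h(z_x)|$ for $|z-z_x|\leq1/K$. By the Schwarz lemma, $|h(z)-h(z_x)|\leq\frac1{10}|h(z_x)|$ on a smaller ball of radius $1/K$ about $z_x$. If $E$ is small, it follows that for some $R_1=1/K$,
$$|h(z)-h(z_0)|\leq\tfrac14|h(z_0)|\qquad\text{for }|z-z_0|\leq R_1 .$$
In particular, $g^x$ is determined by $a=g^x(z_0)$, and we denote it by $g_a$.

Let $\mathcal H$ be the Hilbert space of square integrable holomorphic maps $B(z_0,R_1)\to\C^r$ vanishing at $z_0$, with the normalized $L^2$ norm. The map $a\mapsto g_a-a\in\mathcal H$ is $\frac14$-Lipschitz. By Kirszbraun's theorem it extends to a $\frac14$-Lipschitz map on $\C^r$. On the ball $|z-z_0|\leq cR_1$, the elements of $\mathcal H$ are bounded by their norms. So for these $z$, the map $a\mapsto g_a(z)$ differs from the identity by a $\frac14$-Lipschitz map, and $\Phi(z,a)=(z,g_a(z))$ is locally bi-Lipschitz. We take for $D$ the ball of radius $cR_1/2$, and for $A$ the closure of $\{g^x(z_0):x\in E\}$. By continuity, $u$ is pluriharmonic on every plaque.
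\end{proof}

Next we show that the holonomy is symplectic. For smooth solutions, the argument is that of Semmes \cite{semmes} and Donaldson \cite{donaldson}.

\begin{lem}\label{symplectic}
In a flow box, let $\Phi_z(a)=g_a(z)$ and $T_z=dd^cu(z,\cdot)$. For every $z\in D$, we have $\Phi_z^*T_z=T_{z_0}$ almost everywhere on $A$.
\end{lem}

\begin{proof}
Let $D'$ be an open ball slightly larger than $D$, and $V$ a small neighbourhood of $A$. Put $P_j(z,a)=u_{w_j}(\Phi(z,a))$. Since $u(z,\cdot)$ has bounded Laplacian, $P_j(z,\cdot)$ is bounded in $W^{1,2}(V)$, uniformly for $z\in D'$. Let $\tilde P_j(\cdot,a)$ be the Bergman projection of $P_j(\cdot,a)$ on $D'$. Then $\tilde P_j(z,\cdot)\in W^{1,2}(V)$, and $d_a\tilde P_j(z,a)$ is holomorphic in $z$ for almost every $a$. The same is true of $d_ag_a(z)$, since $g_a$ equals its own projection. Hence the $2$-form
$$\alpha_z=\sum_jd_a\tilde P_j(z,\cdot)\wedge d_a(\Phi_z)_j$$
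depends holomorphically on $z$ at almost every $a$.

By Lemma \ref{discs}, $\tilde P_j(z,\cdot)=P_j(z,\cdot)$ on $A$. Sobolev functions which agree on a set have the same differential almost everywhere on that set. So for each $z$, almost everywhere on $A$,
$$\alpha_z=\Phi_z^*\Big(\sum_jdu_{w_j}\wedge dw_j\Big)=i\,\Phi_z^*T_z .$$
Use this for a countable dense set of $z$. We find that for almost every $a\in A$, the holomorphic function $z\mapsto\alpha_z(a)$ takes purely imaginary values. It is therefore constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{laminar}]
If a semipositive matrix has rank $r$, one of its principal $r\times r$ submatrices is positive definite. Thus almost every point of rank $r$ is $(1/j,1/j)$-nondegenerate along a translate of a coordinate $r$-plane, for some integer $j$. After localizing and rescaling, Proposition \ref{boxes} covers these points by countably many flow boxes $\cK_1,\cK_2,\dots$.

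In a flow box, Lemma \ref{discs} shows that the plaques are tangent to the kernel of $dd^cu$ almost everywhere. So $\Phi^*dd^cu$ has no component involving $dz$ or $d\bar z$ on $D\times A$. By Lemma \ref{symplectic}, it equals $T_{z_0}(a)$ there. Changing variables by $\Phi$, we obtain \eqref{boxformula}. The form $(dd^cu)^r$ has locally bounded coefficients and vanishes where the rank is less than $r$. Hence
$$(dd^cu)^r=\sum_j\int_{A_j}\big[\Gamma_{j,a}\setminus(\cK_1\cup\dots\cup\cK_{j-1})\big]\,d\nu_j(a).$$
After the boundaries of the plaques are removed, the sets in brackets are pairwise disjoint complex submanifolds.

For the last assertion, we may take $v=u$ in Definition \ref{def} at all points of a small ball $E$ about $x_0$ in the given plane. The flow box of Proposition \ref{boxes} is then a neighbourhood of $x_0$.
\end{proof}

\section{Entire Solutions in $\C^m$}

We now prove Theorem \ref{liouville}. We may assume \eqref{normal}. Let $r\leq m-1$ be the essential supremum of the rank of $(u_{i\bar j})$. If $r=0$, then $u$ is pluriharmonic. Otherwise $u\in\cP_r(\C^m)$, and we may assume that the origin is $(\lambda,\epsilon)$-nondegenerate along $\{z=0\}$.

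For $R\geq1$, the function $R^{-2}u(Rx)$ satisfies the same hypotheses, with $\epsilon/R$ in place of $\epsilon$. By Theorem \ref{main}, the leaf through the origin is a graph of slope at most $K$ over a ball of radius $R/K$. These graphs agree by uniqueness. The leaf is thus an entire graph of bounded slope, and so it is a linear subspace. After a linear change of coordinates, it is $\{w=0\}$.

For $\rho>0$, let $h(z)$ be the mean of $u(z,w)-u(z,0)$ over $|w|<\rho$. Since $u(z,0)$ is pluriharmonic, $h$ is plurisubharmonic. Since $\Delta u$ is bounded, so is $h$. Hence $h$ is constant. As $\rho$ is arbitrary, $u_{z_a\bar z_a}=0$ for every $a$. By positivity, $dd^cu$ has no component involving $dz$ or $d\bar z$. Being closed, it is independent of $z$. Therefore $u(z,w)-u(0,w)$ is pluriharmonic. \qed

\section{Geodesics in the Space of K\"ahler Metrics}

In this section we prove Theorem \ref{geodesic}. The local potentials of $\Theta$ belong to $\cP_n$, with $m=n+1$. The variable $\tau$ plays the role of $z$, and coordinates on $M$ play the role of $w$. Constants may now depend on the geodesic and on a compact interval of times.

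We begin with (b). By Theorem \ref{laminar}, finitely many flow boxes cover a neighbourhood of $\{t_0\}\times M$. By uniqueness, their plaques patch together into locally bi-Lipschitz maps $F_t:M\to M$ for $t$ near $t_0$. Each $F_t$ is a local homeomorphism homotopic to the identity, and hence a homeomorphism. Lemma \ref{symplectic} gives $F_t^*\omega_t=\omega_{t_0}$, so $\omega_t^n/\omega^n$ has a positive lower bound. Since $\omega_t\leq C\omega$, this proves (b).

For (a), write $\mu_t=\omega_t^n=\rho_t\,\omega^n$. Call $(t,y)$ \emph{good} if $\phi_t$ has a second order expansion at $y$, and the value $\rho_t(y)$ computed from it is positive. For each $t$, $\mu_t$-almost every point is good. Fix $t_1\in(t_0,1)$. We shall construct the trajectories on $[t_0,t_1)$; times before $t_0$ are treated in the same way.

A good point with $\rho_t(y)\geq2^{-j}$ is $(c2^{-j},\epsilon)$-nondegenerate along $\{t\}\times M$ for some $\epsilon$. By Proposition \ref{boxes}, for each $t\in[t_0,t_1]$ such points are covered by countably many flow boxes over a disc $|\tau-t|\leq R_j$. The radius $R_j>0$ does not depend on $t$ or $\epsilon$.

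Start from a good point $(t_0,x)$ and follow its plaque. Whenever the curve constructed so far passes through a good point at a rational time, prolong it by the plaque of that point, using the smallest admissible $j$. These prolongations are consistent, by the uniqueness in Theorem \ref{main} and analytic continuation. They define $\gamma_x$ near a maximal interval $[t_0,T(x))$ with $T(x)\leq t_1$.

There are only countably many finite chains of boxes. So the map $F_t(x)=\gamma_x(t)$, defined on $\{T>t\}$, is a countable union of bi-Lipschitz pieces. By Lemma \ref{symplectic}, $F_t^*\omega_t=\omega_{t_0}$ almost everywhere on each piece. In particular, $(t,F_t(x))$ is good for $\mu_{t_0}$-almost every $x\in\{T>t\}$. Two trajectories which meet at a good point coincide, so $F_t$ is injective off a null set. It follows that
\begin{equation}\label{dominate}
(F_t)_*\big(\mathbf 1_{\{T>t\}}\,\mu_{t_0}\big)\leq\mu_t .
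\end{equation}
All the measures $\mu_t$ have the same mass. Thus (a) will follow once we show that $Z=\{T<t_1\}$ is $\mu_{t_0}$-null. By construction, for almost every $x\in Z$,
\begin{equation}\label{death}
\rho_t(\gamma_x(t))\to0\qquad\text{as }t\uparrow T(x)\text{ through the rationals}.
\end{equation}

To exclude \eqref{death}, we approximate $\log\rho_t$ by Bergman kernels, following \cite{bb}. Cover $M$ by coordinate balls $U_i'\Subset U_i$, with a partition of unity $\chi_i$ subordinate to the $U_i'$. Let $u_i(t,w)$ be a potential of $\Theta$ over $U_i$, and define
$$b_{i,k}(t,w)=\log\sup\Big\{k^{-n}|s(w)|^2e^{-ku_i(t,w)}:\ s\in\mathcal O(U_i),\ \int_{U_i}|s|^2e^{-ku_i(t,\cdot)}\leq1\Big\}.$$
These functions are locally Lipschitz, and they have the following properties.
\begin{itemize}
\item By Lemma \ref{mean}, $b_{i,k}\leq C_0-1$ over $U_i'$ for large $k$, with $C_0$ independent of $k$.
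\item By Berndtsson's theorem \cite{berndtsson}, the logarithm of the fibrewise Bergman kernel is plurisubharmonic in $(\tau,w)$. That is, $dd^cb_{i,k}\geq-k\Theta$.
\item At a good point, $b_{i,k}$ converges as $k\to\infty$ to $\log\det(\partial_w\bar\partial_wu_i)-n\log\pi$, which differs from $\log\rho_t$ by a bounded amount. This is the usual leading asymptotics of the Bergman kernel, which uses only the second order expansion of the weight at that point; see \cite[Section 2]{bb}.
\end{itemize}

Put $\ell_{i,k}=\log(C_0-b_{i,k})\geq0$. Dropping the indices, we have
$$-dd^c\ell\geq i\partial\ell\wedge\bar\partial\ell-k\Theta .$$
Multiply by $\chi^2\Theta^n$, where $\chi$ is a cutoff function, and use $\Theta^{n+1}=0$. Stokes' theorem and the Cauchy-Schwarz inequality give
$$\int\chi^2\,i\partial\ell\wedge\bar\partial\ell\wedge\Theta^n\leq4\int i\partial\chi\wedge\bar\partial\chi\wedge\Theta^n\leq C .$$
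The computation is justified by mollifying $b_{i,k}$, since $\Theta$ has bounded coefficients.

Where $\rho_t>0$, the kernel of $\Theta$ is spanned by a vector $\xi=\partial_\tau+V$ with $V$ tangent to $M$, and
$$i\partial h\wedge\bar\partial h\wedge\Theta^n=|\xi h|^2\,i\,d\tau\wedge d\bar\tau\wedge\omega_t^n .$$
Nothing depends on the imaginary part of $\tau$. We therefore obtain, with $C$ independent of $k$,
\begin{equation}\label{energy}
\int_{t_0}^{t_1}\!\int_M\Big(|\xi|^2+\sum_i\chi_i|\xi\ell_{i,k}|^2\Big)\,d\mu_t\,dt\leq C .
\end{equation}

For $\Lambda>0$, define $L_k=\sum_i\chi_i\min(\ell_{i,k},\Lambda)$. At a good point, the limits of the $\ell_{i,k}$ all lie within $C$ of $\log(1+|\log\rho_t|)$. Also $\sum_i\xi\chi_i=0$. Hence \eqref{energy} and dominated convergence give
$$\limsup_{k\to\infty}\int_{t_0}^{t_1}\!\int_M|\xi L_k|\,d\mu_t\,dt\leq C,$$
with $C$ independent of $\Lambda$.

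By \eqref{dominate} and Lemma \ref{discs}, along almost every trajectory the derivative of $L_k(t,\gamma_x(t))$ is $2\re\xi L_k$ for almost every $t$. Let $\mathrm{Var}_k(x)$ be the total variation of this function on $[t_0,T(x))$. Using \eqref{dominate} once more, we get $\limsup_k\int\mathrm{Var}_k\,d\mu_{t_0}\leq C$. On the other hand, \eqref{death} shows that for almost every $x\in Z$,
$$\liminf_{k\to\infty}\mathrm{Var}_k(x)\geq\Lambda-\log\big(1+|\log\rho_{t_0}(x)|\big)-C .$$
Applying Fatou's lemma and letting $\Lambda\to\infty$, we conclude that $\mu_{t_0}(Z)=0$. Since $t_1<1$ was arbitrary, this completes the proof of Theorem \ref{geodesic}. \qed

\begin{thebibliography}{99}

\bibitem{bk} E. Bedford and M. Kalka, \emph{Foliations and complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. 30 (1977).

\bibitem{bls} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV}, Invent. Math. 112 (1993).

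\bibitem{bt} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976).

\bibitem{bb} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).

\bibitem{berndtsson} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006).

\bibitem{blocki} Z. B\l ocki, \emph{Regularity of the degenerate Monge-Amp\`ere equation on compact K\"ahler manifolds}, Math. Z. 244 (2003).

\bibitem{chen} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).

\bibitem{ct} X. X. Chen and G. Tian, \emph{Geometry of K\"ahler metrics and foliations by holomorphic discs}, Publ. Math. IH\'ES 107 (2008).

\bibitem{ctw} J. Chu, V. Tosatti and B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017).

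\bibitem{dl} T. Darvas and L. Lempert, \emph{Weak geodesics in the space of K\"ahler metrics}, Math. Res. Lett. 19 (2012).

\bibitem{dpz} S. Dinew, S. Pli\'s and X. Zhang, \emph{Regularity of degenerate Hessian equations}, arXiv:1805.05761.

\bibitem{donaldson} S. K. Donaldson, \emph{Holomorphic discs and the complex Monge-Amp\`ere equation}, J. Symplectic Geom. 1 (2002).

\bibitem{dujardin} R. Dujardin, \emph{Wermer examples and currents}, Geom. Funct. Anal. 20 (2010).

\bibitem{hn} P. Hartman and L. Nirenberg, \emph{On spherical image maps whose Jacobians do not change sign}, Amer. J. Math. 81 (1959).

\bibitem{lempert} L. Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France 109 (1981).

\bibitem{lv} L. Lempert and L. Vivas, \emph{Geodesics in the space of K\"ahler metrics}, Duke Math. J. 162 (2013).

\bibitem{lindholm} N. Lindholm, \emph{Sampling in weighted $L^p$ spaces of entire functions in $\C^n$ and estimates of the Bergman kernel}, J. Funct. Anal. 182 (2001).

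\bibitem{ohsawa} T. Ohsawa, \emph{On the extension of $L^2$ holomorphic functions II}, Publ. Res. Inst. Math. Sci. 24 (1988).

\bibitem{ot} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987).

\bibitem{picard} S. Picard, \emph{A priori estimates of the degenerate Monge-Amp\`ere equation on K\"ahler manifolds of non-negative bisectional curvature}, Math. Res. Lett. 20 (2013).

\bibitem{rwn} J. Ross and D. Witt Nystr\"om, \emph{Harmonic discs of solutions to the complex homogeneous Monge-Amp\`ere equation}, Publ. Math. IH\'ES 122 (2015).

\bibitem{semmes} S. Semmes, \emph{Complex Monge-Amp\`ere and symplectic manifolds}, Amer. J. Math. 114 (1992).

\end{thebibliography}

\end{document}
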